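\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ci}{\mathrm{i}}
\tikzset{vertex/.style={fill=black,circle,inner sep=0pt,minimum size=4pt}}

\begin{document}

\title{Distinct Angles in Planar Point Sets and the\\ Corr\'adi--Erd\H{o}s--Hajnal Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
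Take $n$ points in the plane, not all on a line, and record the angle formed by every triple. A regular $n$-gon produces only $n-2$ different values, and Corr\'adi, Erd\H{o}s and Hajnal conjectured that no set produces fewer. Behind this conjecture lies a structural question: which point sets determine few angles?

We prove the conjecture for all sufficiently large $n$ and find every extremal set. More generally, we show that for some $c>0$, every large set with at most $n^{1+c}$ angles is contained in a circle together with its center, or in a line together with a pair of mirror images. In particular, $n$ points in general position determine more than $n^{1+c}$ angles when $n$ is large. The proof writes angles as ratios of complex slopes and reads the relation among the slopes of a complete quadrangle as a unit equation.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in the plane, not all on a line. The lines through pairs of points of $P$ have at least $2\lfloor n/2\rfloor$ different slopes, by a theorem of Ungar \cite{ungar}, and this bound is sharp.

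The corresponding question for angles is due to Corr\'adi, Erd\H{o}s and Hajnal; see \cite{erdospurdy} and \cite[Section~6.2]{bmp}. They conjectured that the triples of $P$ determine at least $n-2$ different angles. Angles are taken in $[0,\pi)$, so collinear triples contribute the single value $0$. The three sets in Figure~\ref{fig:extremal} attain this bound.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.2]
  \draw[gray] (0,0) circle (1);
  \foreach \j in {0,...,8} \node[vertex] at (90+40*\j:1) {};
\end{tikzpicture}
\qquad
\begin{tikzpicture}[scale=1.2]
  \draw[gray] (0,0) circle (1);
  \foreach \j in {0,...,7} {\draw[gray] (0,0)--(45*\j:1); \node[vertex] at (45*\j:1) {};}
  \node[vertex] at (0,0) {};
\end{tikzpicture}
\qquad
\begin{tikzpicture}[scale=1.2]
  \draw[gray] (-2.6,0)--(2.6,0);
  \foreach \x in {-2.414,-1,-0.414,0,0.414,1,2.414}
    {\draw[gray] (0,1)--(\x,0)--(0,-1); \node[vertex] at (\x,0) {};}
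  \node[vertex] at (0,1) {};
  \node[vertex] at (0,-1) {};
\end{tikzpicture}
\caption{Three sets of nine points, each determining seven angles in $[0,\pi)$.}
\label{fig:extremal}
\end{figure}

This paper shows that all large sets with few angles resemble these examples. There are absolute constants $c>0$ and $n_0$ for which the following results hold whenever $n\ge n_0$. Theorem~\ref{thm:structure} states that some point of $P$ is the apex of more than $n^{1+c}$ different angles, unless $P$ is contained in a circle together with its center, or in a line together with a pair of mirror images. Theorem~\ref{thm:ceh} deduces the Corr\'adi--Erd\H{o}s--Hajnal conjecture, and shows that equality holds only for the three families in Figure~\ref{fig:extremal}. Theorem~\ref{thm:general} shows that, in general position, all but two of the points are apices of more than $n^{1+c}$ different angles.

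The constants are effective, but $c$ is very small and $n_0$ is very large. We do not prove the conjecture for $n<n_0$.

Our starting point is the algebraic description of angle constraints by Dewar, Grasegger, Nixon, Rosen, Sims, Sitharam and Urizar \cite[Section~5]{dewar}. In the coordinates $(z,\bar z)$, they write $\exp(2\ci\theta)$ as the ratio of the slope variables of the two lines forming the angle $\theta$. Relations among angles then come from relations among slopes, the smallest of which is carried by the graph $K_4$. They use this to study generic rigidity, and we apply it to highly non-generic point sets. If a point is the apex of few angles, then the slopes through it have a small ratio set. The $K_4$ relation turns out to be incompatible with three such points, except along a few lines and circles.

\subsection{Previous work on distinct angles}

The weak Dirac theorem of Beck \cite{beck} and Szemer\'edi and Trotter \cite{st} provides a point on linearly many connecting lines, and hence a linear lower bound for the number of angles. Fleischmann et al.\ \cite{variants} obtained the bound $n/6$ in this way. If no three points are collinear, then a vertex of the convex hull already gives $n-2$ angles. The difficulty of the conjecture therefore lies in sets with many collinear triples. Examples with linearly many angles, supported on a circle or on a line, appear in \cite{variants,kpr}.

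A set is in \emph{general position} if it has no three points on a line and no four on a circle. Fleischmann, Konyagin, Miller, Palsson, Pesikoff and Wolf \cite{genpos} found such sets with $O(n^2)$ angles, while their lower bound is linear. The result closest to ours is due to Konyagin, Passant and Rudnev \cite{kpr}. Using incidence geometry, they proved that $n$ points in convex position determine $\Omega(n^{5/4})$ angles, apart from the cocircular case. Their argument relies on the ordering that convex position provides. Their exponent is much better than ours, but our theorem applies to every point set. As far as we know, no superlinear bound was previously available in general position.

\subsection{Related methods in the literature}

We use two deep theorems: the bound of Evertse, Schlickewei and Schmidt for unit equations \cite{ess}, and the weak polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{ggmt}. The idea of combining these statements comes from sum-product theory. It goes back to Chang \cite{chang}, when the second was still a conjecture, and was developed further by Mudgal \cite{mudgal}. Schwartz \cite{schwartz} applied unit equations to unit distances whose directions lie in a group of small rank.

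The relations among the slopes of a graph were studied by Martin \cite{martin}. For $K_4$, the relation is a form of the trigonometric Ceva theorem. Poonen and Rubinstein \cite{pr} analyzed such a relation through its vanishing subsums in order to find the concurrent diagonals of a regular polygon. Finally, our route to an exact bound, through a structure theorem for large sets, follows the pattern of Green and Tao's work on ordinary lines \cite{gt}.

\subsection{Outline}

Section~\ref{sec:basic} introduces the slope variables, derives the $K_4$ relation and determines where it degenerates. Section~\ref{sec:three} treats three apices whose slopes have small ratio sets. In Section~\ref{sec:structure} we obtain the structure of sets with few angles, and in Section~\ref{sec:minimum} we find the exact minimum. Section~\ref{sec:repeated} applies the same method to repeated angles.

\section{Basic definitions}\label{sec:basic}

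We identify the plane with $\CC$. For distinct points $z,a,w$, the angle $\angle zaw\in[0,\pi]$ is the unsigned angle with apex $a$.

\begin{definition}
Let $P\subset\CC$ be finite.
\begin{itemize}
\item For $a\in P$, let $\Theta_a(P)$ be the set of values in $[0,\pi)$ taken by $\angle zaw$, for distinct $z,w\in P\setminus\{a\}$. The \emph{angle set} of $P$ is $\Theta(P)=\bigcup_{a\in P}\Theta_a(P)$.
\item $P$ is \emph{circular} if it is contained in the union of a circle and its center.
\item $P$ is \emph{axial} if it is contained in $\ell\cup\{a,a'\}$, where $\ell$ is a line and $a'$ is the mirror image of $a$ in $\ell$.
\end{itemize}
\end{definition}

\begin{example}\label{ex:extremal}
Let $R_n$ be the set of $n$-th roots of unity. For odd $n\ge5$, put
\[
W_n=R_{n-1}\cup\{0\},\qquad
F_n=\{\ci,-\ci\}\cup\Big\{\cot\frac{j\pi}{n-1}:1\le j\le n-2\Big\}.
\]
Figure~\ref{fig:extremal} shows $R_9$, $W_9$ and $F_9$, up to rotation.

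If the angles of a non-degenerate triangle are multiples of $\pi/M$, then each is one of $\pi/M,\dots,(M-2)\pi/M$. All angles of $R_n$ are multiples of $\pi/n$, and $0$ does not occur. In $W_n$ and $F_n$, the directions of any two connecting lines differ by a multiple of $\pi/(n-1)$, so there are at most $n-3$ non-zero angles. Hence each of the three sets has at most $n-2$ angles.
\end{example}

\subsection{Slope variables}

Following \cite{dewar}, we define the \emph{slope} of the line through distinct points $a$ and $z$ to be
\[
m_a(z)=\frac{z-a}{\bar z-\bar a}.
\]
This number has modulus one, and $m_a(z)=m_a(w)$ if and only if $a,z,w$ lie on a line. More generally,
\begin{equation}\label{eq:ratio}
\frac{m_a(z)}{m_a(w)}=\exp(\pm2\ci\,\angle zaw).
\end{equation}
For $D\subset\CC^*$ we write $D/D=\{x/y:x,y\in D\}$. The next lemma is immediate from \eqref{eq:ratio}.

\begin{lemma}\label{lem:ratio}
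Let $a\in P$, $Q\subseteq P\setminus\{a\}$ and $D=m_a(Q)$. Then $|D/D|\le2|\Theta_a(P)|+1$.
\end{lemma}

The slopes from three fixed points to a fourth point satisfy the following relation.

\begin{lemma}\label{lem:k4}
Let $a_1,a_2,a_3,z$ be distinct points. Put $m_j=m_{a_j}(z)$ and $b_j=a_{j+2}-a_{j+1}$, with indices modulo $3$. Then
\begin{equation}\label{eq:k4}
b_1m_1+b_2m_2+b_3m_3+\bar b_1m_2m_3+\bar b_2m_3m_1+\bar b_3m_1m_2=0.
\end{equation}
\end{lemma}

\begin{proof}
By definition, $z-m_j\bar z=a_j-m_j\bar a_j$. Multiply this equation by $m_{j+1}-m_{j+2}$ and sum over $j$. The left-hand sides sum to zero, and the right-hand sides sum to the expression in \eqref{eq:k4}.
\end{proof}

All six terms of \eqref{eq:k4} are non-zero. They are unchanged when the four points are translated. Relabeling $a_1,a_2,a_3$ permutes them, up to a common sign.

\subsection{The special curves of a triple}

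\begin{definition}
The \emph{special curves} of three distinct points $a_1,a_2,a_3$ are:
\begin{itemize}
\item the lines through two of the points;
\item the circle through all three, if they are not collinear;
\item whenever one of the points is equidistant from the other two, the perpendicular bisector of those two, and the circle through those two that is centered at the first.
\end{itemize}
We denote the union of the special curves by $\Sigma(a_1,a_2,a_3)$.
\end{definition}

There are at most six special lines and at most four special circles. We now show that they account for every way in which \eqref{eq:k4} splits into weighted homogeneous parts.

\begin{lemma}\label{lem:degenerate}
In the setting of Lemma~\ref{lem:k4}, let $k\in\ZZ^3$ be non-zero, and give the six terms of \eqref{eq:k4} the weights
\[
k_1,\quad k_2,\quad k_3,\quad k_2+k_3,\quad k_3+k_1,\quad k_1+k_2,
\]
in that order. If the terms of each weight sum to zero, then $z\in\Sigma(a_1,a_2,a_3)$.
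\end{lemma}

\begin{proof}
Since the terms are non-zero, no weight occurs exactly once. After relabeling, and replacing $k$ by $-k$ if necessary, we may assume that $k_1\ge k_2\ge k_3$ and $k_2\ge0$.

Suppose that $k_2>0$. The weight $k_1+k_2$ exceeds every $k_j$, so it equals $k_3+k_1$ or $k_2+k_3$. In both cases $k_2=k_3$. The weight $k_2+k_3=2k_2$ must also be repeated, so $k_1=2k_2$ or $k_1=k_2$. Suppose instead that $k_2=0$. Then the weight $0$ must be repeated, so one of $k_1$, $k_3$ and $k_1+k_3$ vanishes. Up to relabeling and scaling, four cases remain.

\medskip\noindent\emph{Case $k=(1,1,1)$.} Translate so that $z=0$, which gives $m_j=a_j/\bar a_j$. The sum $b_1m_1+b_2m_2+b_3m_3$ vanishes, and it is the determinant with rows $(1,a_j,a_j/\bar a_j)$. Dividing row $j$ by $a_j$, we see that the rows $(1/a_j,1,1/\bar a_j)$ are dependent. Thus the three points $1/a_j$ are collinear. Hence $z,a_1,a_2,a_3$ lie on a common line or circle.

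\medskip\noindent\emph{Case $k=(1,0,0)$.} Again take $z=0$. The terms of weight $1$ give
\[
0=b_1+\bar b_2m_3+\bar b_3m_2
=a_3-a_2+(\bar a_1-\bar a_3)m_3+(\bar a_2-\bar a_1)m_2
=\bar a_1(m_3-m_2).
\]
So $m_2=m_3$, and $z$ lies on the line through $a_2$ and $a_3$.

\medskip\noindent\emph{Case $k=(0,1,-1)$.} Translate so that $a_1=0$. The terms of weight $1$ give $b_2+\bar b_3m_1=0$, that is, $a_3=m_1\bar a_2$. The map $w\mapsto m_1\bar w$ is the reflection in the line through $a_1$ and $z$. This line is therefore the perpendicular bisector of $a_2$ and $a_3$, and it is special because it contains $a_1$.

\medskip\noindent\emph{Case $k=(2,1,1)$.} Again take $a_1=0$. The terms of weight $1$ give $a_3m_2=a_2m_3$. In particular, $a_2$ and $a_3$ have the same modulus $R$. Clearing denominators gives
\[
0=a_3(z-a_2)(\bar z-\bar a_3)-a_2(z-a_3)(\bar z-\bar a_2)=(a_3-a_2)(|z|^2-R^2).
\]
So $z$ lies on the circle through $a_2$ and $a_3$ centered at $a_1$.
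\end{proof}

\section{Three apices with small ratio sets}\label{sec:three}

In this section we bound the number of points outside the special curves. We do this first when the slopes lie in a group of small rank, and then when they have small ratio sets. The \emph{rank} of an abelian group $\Gamma$ is $\dim_\QQ(\Gamma\otimes\QQ)$, so torsion does not contribute to it. The symbols $C,C_1,C_2,\dots$ denote absolute constants, each at least $1$.

\subsection{Slopes in a group of small rank}

\begin{theorem}[{\cite[Theorem~1.1]{ess}}]\label{thm:ess}
Let $\gamma_1,\dots,\gamma_s\in\CC^*$, and let $H$ be a subgroup of $(\CC^*)^s$ of finite rank $r$. The equation $\gamma_1x_1+\dots+\gamma_sx_s=1$ has at most $\exp\big((6s)^{3s}(r+1)\big)$ solutions $x\in H$ for which no non-empty subsum of the left-hand side vanishes.
\end{theorem}

It is essential for us that this bound does not depend on the coefficients.

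\begin{proposition}\label{prop:rank}
Let $a_1,a_2,a_3$ be distinct points, and let $\Gamma\le\CC^*$ have finite rank $r$. At most $C_1^{\,r+1}$ points $z\notin\Sigma(a_1,a_2,a_3)$ satisfy $m_{a_j}(z)\in\Gamma$ for $j=1,2,3$.
\end{proposition}

\begin{proof}
Let $z$ be such a point. It is not on the line through $a_1$ and $a_2$, so it is determined by its slope vector $m=(m_1,m_2,m_3)$. Each term of \eqref{eq:k4} is a constant times a monomial $m^v$, with exponent vector $v\in\ZZ^3$.

Partition the six terms into blocks, each of which sums to zero at $z$ and is minimal with this property. Every block has at least two terms, so there are at most three blocks. The number of partitions is bounded, and so it suffices to count the points $z$ that yield one fixed partition.

Let $\Lambda\le\ZZ^3$ be generated by the differences of exponent vectors belonging to a common block. If $\Lambda$ had rank less than $3$, there would be a non-zero $k\in\ZZ^3$ orthogonal to $\Lambda$. The weight $k\cdot v$ would then be constant on each block, and Lemma~\ref{lem:degenerate} would give $z\in\Sigma(a_1,a_2,a_3)$. Hence $\Lambda$ has finite index in $\ZZ^3$. This index depends only on the partition, so it is bounded by an absolute constant.

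Take a block with $s+1$ terms, where $1\le s\le5$. Dividing by the negative of one of its terms gives an equation as in Theorem~\ref{thm:ess}. Its coefficients depend only on $a_1,a_2,a_3$. Its unknowns are ratios of monomials of the block, and they form an element of the group $\Gamma^s$, which has rank at most $5r$. No subsum vanishes, by the minimality of the block. So these ratios take at most $\exp\big(30^{15}(5r+1)\big)$ values.

The ratios in all the blocks together determine the restriction to $\Lambda$ of the homomorphism $\ZZ^3\to\CC^*$, $v\mapsto m^v$. A homomorphism $\Lambda\to\CC^*$ has exactly $[\ZZ^3:\Lambda]$ extensions to $\ZZ^3$. The fixed partition therefore arises from at most $[\ZZ^3:\Lambda]\exp\big(3\cdot30^{15}(5r+1)\big)$ points.
\end{proof}

\subsection{From small ratio sets to small rank}

The following result is the weak polynomial Freiman--Ruzsa theorem over $\ZZ$. Its proof in \cite{ggmt} uses a reduction of Green, Manners and Tao \cite{gmt}.

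\begin{theorem}[{\cite[Theorem~1.3]{ggmt}}]\label{thm:pfr}
Let $K\ge2$, and let $B\subset\ZZ^d$ be a finite non-empty set with $|B+B|\le K|B|$. Then there is a subset $B'\subseteq B$ with $|B'|\ge K^{-C_2}|B|$ whose affine span has dimension at most $C_2\log K$.
\end{theorem}

We also use Pl\"unnecke's inequality \cite[Section~6.5]{taovu}: if $X,Y$ are finite non-empty subsets of an abelian group and $|X+Y|\le K|X|$, then $|Y+Y+Y|\le K^3|X|$. It lets us pass from $\ZZ^d$ to $\CC^*$, which has torsion, by a standard argument.

\begin{lemma}\label{lem:cover}
Let $K\ge2$, and let $D\subset\CC^*$ be a finite non-empty set with $|D/D|\le K|D|$. Then $D$ is covered by at most $K^{C_3}$ subgroups of $\CC^*$, each of rank at most $C_3\log K$.
\end{lemma}

\begin{proof}
Let $G$ be the group generated by $D$, written additively, and let $\varphi\colon G\to\ZZ^d$ be the quotient by its torsion subgroup. Put $B=\varphi(D)$, and let $F$ be a largest fiber of $\varphi|_D$, so that $|D|\le|F|\,|B|$. Every element of $B+B+\varphi(F)$ has at least $|F|$ preimages in $D+D+D$. Pl\"unnecke's inequality with $X=-D$ and $Y=D$ gives
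\[
|F|\,|B+B|\le|D+D+D|\le K^3|D|\le K^3|F|\,|B|.
\]
By Theorem~\ref{thm:pfr}, there is a subset $B'\subseteq B$ with $|B'|\ge K^{-3C_2}|B|$ such that the group $H$ generated by $B'-B'$ has rank at most $3C_2\log K$.

Let $T\subseteq B$ contain one element from each coset of $H$ that meets $B$. The sets $t+B'$ with $t\in T$ are disjoint subsets of $B+B$, so $|T|\le K^{3+3C_2}$. The groups $\varphi^{-1}(H+\ZZ t)$ with $t\in T$ cover $D$, and each has rank at most $3C_2\log K+1$.
\end{proof}

\begin{theorem}\label{thm:three}
There is an absolute constant $C$ with the following property. Let $a_1,a_2,a_3$ be distinct points, let $Q\subset\CC\setminus\{a_1,a_2,a_3\}$ be finite and non-empty, and put $D_j=m_{a_j}(Q)$. If $K\ge2$ and $|D_j/D_j|\le K|D_j|$ for $j=1,2,3$, then
\[
|Q\setminus\Sigma(a_1,a_2,a_3)|\le K^{C}.
\]
\end{theorem}

\begin{proof}
Cover each $D_j$ by subgroups as in Lemma~\ref{lem:cover}. Choosing one subgroup from each cover and taking their product, we obtain at most $K^{3C_3}$ groups, each of rank at most $3C_3\log K$. For every $z\in Q$, one of these groups contains all three slopes $m_{a_j}(z)$. Proposition~\ref{prop:rank} gives
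\[
|Q\setminus\Sigma(a_1,a_2,a_3)|\le K^{3C_3}\,C_1^{\,3C_3\log K+1}.
\]
Since $K\ge2$, this is at most a fixed power of $K$.
\end{proof}

\section{A necessary condition for few angles}\label{sec:structure}

From now on we fix $c=1/(4C)$, with $C$ as in Theorem~\ref{thm:three}. We let $n_0$ be a sufficiently large absolute constant, and $P$ is a set of $n\ge n_0$ points. We call a point $a\in P$ \emph{poor} if $|\Theta_a(P)|\le n^{1+c}$.

\begin{lemma}\label{lem:poor}
Let $a_1,a_2,a_3\in\CC$ be distinct, and let $Q\subseteq P\setminus\{a_1,a_2,a_3\}$. Suppose that, for each $j$, one of the following holds:
\begin{enumerate}
\item $a_j$ is a poor point of $P$ and $|m_{a_j}(Q)|\ge3n^{1-c}$;
\item $|m_{a_j}(Q)|=1$.
\end{enumerate}
Then $|Q\setminus\Sigma(a_1,a_2,a_3)|\le\sqrt n$.
\end{lemma}

\begin{proof}
Put $K=n^{2c}$ and $D_j=m_{a_j}(Q)$. In the first case, Lemma~\ref{lem:ratio} gives $|D_j/D_j|\le3n^{1+c}\le K|D_j|$. In the second case, $|D_j/D_j|=|D_j|$. So Theorem~\ref{thm:three} applies, and $K^C=\sqrt n$.
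\end{proof}

This already settles the case of general position, and somewhat more.

\begin{theorem}\label{thm:general}
Let $P$ be a set of $n\ge n_0$ points with no three on a line and at most $n/5$ on any circle. Then all but at most two points $a\in P$ satisfy $|\Theta_a(P)|>n^{1+c}$.
\end{theorem}

\begin{proof}
Suppose that $a_1,a_2,a_3$ are distinct poor points, and let $Q$ consist of the other points of $P$. Then $|m_{a_j}(Q)|=n-3$ for each $j$. The special curves contain at most $12+4n/5$ points of $P$. Lemma~\ref{lem:poor} gives $n-3\le\sqrt n+12+4n/5$, which is false for large $n$.
\end{proof}

\begin{example}
Two exceptional points can occur, even in general position. On the hyperbola $xy=1$, take the points $(t,1/t)$ with $t=\pm1$ and with $t=\cot(j\pi/(4n))$ for $1\le j\le n-2$. No three are collinear. The parameters of four concyclic points of the hyperbola are the roots of a monic quartic with constant term $1$, whereas any four of our parameters have a product of modulus greater than $1$. So no four of the points are concyclic.

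The lines joining $(t,1/t)$ to $(1,1)$ and to $(-1,-1)$ have gradients $-1/t$ and $1/t$. Thus all angles at these two points are multiples of $\pi/(4n)$, and each point is the apex of at most $4n$ different angles.
\end{example}

To remove all assumptions on $P$, we use the weak Dirac theorem.

\begin{theorem}[\cite{beck,st}]\label{thm:dirac}
There is an absolute constant $\delta>0$ such that every non-collinear set of $N$ points in the plane contains a point that is joined to the others by at least $\delta N$ different lines.
\end{theorem}

\begin{theorem}\label{thm:structure}
Let $P$ be a set of $n\ge n_0$ points that is neither circular nor axial. Then $|\Theta_a(P)|>n^{1+c}$ for some $a\in P$.
\end{theorem}

\begin{proof}
We assume that every point of $P$ is poor, and show that $P$ is circular or axial. Note that a line or circle which is not special for a triple meets the special curves of that triple in at most $20$ points.

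\medskip\noindent\emph{Case 1: some line $\ell$ contains at least $n/20$ points of $P$.}
If at most one point of $P$ lies off $\ell$, then $P$ is axial. Otherwise, let $a_2,a_3$ be any two distinct points of $P\setminus\ell$. Choose $a_1\in\ell\setminus P$ and put $Q=P\cap\ell$. Then $|m_{a_1}(Q)|=1$, while $|m_{a_2}(Q)|=|m_{a_3}(Q)|=|Q|\ge n/20$.

By Lemma~\ref{lem:poor}, the special curves contain at least $n/20-\sqrt n>20$ points of $\ell$. So $\ell$ is special. Every special line contains $a_2$ or $a_3$, except possibly the perpendicular bisector of these two points. Hence $a_2$ and $a_3$ are mirror images in $\ell$. As this holds for any two points of $P\setminus\ell$, the set $P$ is axial.

\medskip\noindent\emph{Case 2: every line contains fewer than $n/20$ points of $P$.}
Apply Theorem~\ref{thm:dirac} to $P$ to obtain a point $a_1$, then to $P\setminus\{a_1\}$ to obtain $a_2$, and then to $P\setminus\{a_1,a_2\}$ to obtain $a_3$. With $Q=P\setminus\{a_1,a_2,a_3\}$, we have $|m_{a_j}(Q)|\ge\delta(n-2)-2$ for each $j$. By Lemma~\ref{lem:poor}, the special curves contain at least $n-3-\sqrt n$ points of $P$. The special lines contain fewer than $3n/10$ of them. Since there are at most four special circles, one of them, say $S$, contains at least $n/8$ points of $P$.

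Now let $a_1'$ be any point of $P\setminus S$. Choose distinct $a_2',a_3'\in P\cap S$ and put $Q'=(P\cap S)\setminus\{a_2',a_3'\}$. A line meets $S$ at most twice, so $|m_{a_j'}(Q')|\ge|Q'|/2\ge n/16-1$ for each $j$. Lemma~\ref{lem:poor} shows, as in Case~1, that $S$ is special for the triple $a_1',a_2',a_3'$. It does not pass through $a_1'$, so it is centered at one of the three points. This point must be $a_1'$, since the other two lie on $S$. Hence $P$ is circular.
\end{proof}

Example~\ref{ex:extremal} shows that both exceptions are needed, including the center of the circle and the second point off the line. The best possible value of $c$ remains open. The construction in \cite{genpos} shows that it is at most $1$.

\section{The minimum number of angles}\label{sec:minimum}

Theorem~\ref{thm:structure} reduces the Corr\'adi--Erd\H{o}s--Hajnal conjecture for large $n$ to circular and axial sets. We treat these in three elementary lemmas, which do not require $n$ to be large.

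\begin{lemma}\label{lem:circle}
Let $S$ be a set of $s\ge3$ points on a circle. Then $|\Theta(S)|\ge s-2$, with equality if and only if $S$ is similar to $R_s$.
\end{lemma}

\begin{proof}
Label the points $z_1,\dots,z_s$ in cyclic order, with indices modulo $s$. For each $j$, the $s-2$ angles $\angle z_{j+1}z_jz_{j+k}$, where $2\le k\le s-1$, form a strictly increasing list. This proves the bound.

If equality holds, then the lists for different $j$ coincide. The first entry of the $j$-th list is half of the arc from $z_{j+1}$ to $z_{j+2}$. So all these arcs are equal, and $S$ is regular. The converse follows from Example~\ref{ex:extremal}.
\end{proof}

\begin{lemma}\label{lem:center}
Let $P$ consist of $n-1\ge4$ points on a circle together with its center. Then $|\Theta(P)|\ge n-2$, with equality if and only if $n$ is odd and $P$ is similar to $W_n$.
\end{lemma}

\begin{proof}
Write $P=S\cup\{o\}$, where $o$ is the center, and put $s=n-1$.

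Suppose first that $S$ is regular. If $s$ is even, then $0\in\Theta(P)\setminus\Theta(S)$, so $|\Theta(P)|=s-1$ by Lemma~\ref{lem:circle} and Example~\ref{ex:extremal}. If $s$ is odd, then isosceles triangles with apex $o$ have the base angles $\pi/2-\pi/s$ and $\pi/2-2\pi/s$. These are not multiples of $\pi/s$, so $|\Theta(P)|\ge s$.

Now suppose that $S$ is not regular. Then $|\Theta(P)|\ge|\Theta(S)|\ge s-1$ by Lemma~\ref{lem:circle}. Assume for a contradiction that $|\Theta(P)|=s-1$, so that $\Theta(P)=\Theta(S)$. Then $0\notin\Theta(P)$, and so no two points of $S$ are antipodal. Put
\[
T=\{\tfrac12\angle zow: z,w\in S,\ z\ne w\}\subset(0,\pi/2).
\]
By the inscribed angle theorem, every acute angle in $\Theta(S)$ belongs to $T$. For $t\in T$, the acute angle $\pi/2-t$ is a base angle of a triangle $zow$. It therefore lies in $\Theta(P)=\Theta(S)$, and hence in $T$. Thus $t\mapsto\pi/2-t$ permutes $T$, and $T\subseteq\Theta(P)$.

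Fix $z\in S$. The lines joining $o$ to the points of $S$ are distinct. So the lines $ow$ with $w\in S\setminus\{z\}$ are obtained by rotating the line $oz$ counterclockwise through $s-1$ different angles $\phi\in(0,\pi)$. In each case $\angle zow$ is $\phi$ or $\pi-\phi$, and so $\phi/2\in T$. This shows that $|T|\ge s-1$. Finally, the central angle $2\max T$ lies in $\Theta(P)\setminus T$. Hence $|\Theta(P)|\ge s$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:axial}
Let $P$ be a non-collinear axial set of $n\ge5$ points. Then $|\Theta(P)|\ge n-2$, with equality if and only if $n$ is odd and $P$ is similar to $F_n$.
\end{lemma}

\begin{proof}
After a similarity, $P$ consists of real points $x_1<\dots<x_s$, the point $a=\ci$, and possibly the point $\bar a$. Thus $s\ge n-2\ge3$. Let $\theta_j\in(0,\pi)$ be the argument of $a-x_j$, so that $x_j=-\cot\theta_j$ and $\theta_1<\dots<\theta_s$. Then $\Theta(P)$ contains $0$ and each of the following three lists of $s-1$ distinct non-zero angles:
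\begin{align*}
\angle ax_jx_s&=\theta_j && (1\le j\le s-1),\\
\angle x_1ax_{j+1}&=\theta_{j+1}-\theta_1 && (1\le j\le s-1),\\
\angle ax_jx_1&=\pi-\theta_j && (2\le j\le s).
\end{align*}
In particular, $|\Theta(P)|\ge s\ge n-2$.

Suppose that equality holds. Then $\bar a\in P$, and each list consists of all the non-zero angles of $P$. Comparing the first two lists gives $\theta_j=j\theta_1$ for $1\le j\le s$. Comparing the smallest entries of the first and third gives $\pi-\theta_s=\theta_1$. Hence $\theta_j=j\pi/(n-1)$. The angle $\angle\bar aax_1=\pi/2-\theta_1$ must also be a multiple of $\theta_1$, so $n$ is odd and $P=F_n$. The converse follows from Example~\ref{ex:extremal}.
\end{proof}

\begin{theorem}\label{thm:ceh}
Let $P$ be a set of $n\ge n_0$ points in the plane, not all on a line. Then $P$ determines at least $n-2$ different angles in $[0,\pi)$. Equality holds if and only if $P$ is similar to $R_n$, or $n$ is odd and $P$ is similar to $W_n$ or $F_n$.
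\end{theorem}

\begin{proof}
If $P$ is neither circular nor axial, then $|\Theta(P)|>n^{1+c}>n-2$ by Theorem~\ref{thm:structure}. Otherwise, one of Lemmas~\ref{lem:circle}, \ref{lem:center} and~\ref{lem:axial} applies.
\end{proof}

Some authors count only the angles of non-degenerate triangles, as in \cite{variants}. The classification of the extremal sets answers that version too.

\begin{corollary}
For $n\ge n_0$, the minimum number of angles in $(0,\pi)$ determined by $n$ non-collinear points is $n-2$ if $n$ is even, and $n-3$ if $n$ is odd.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:ceh} there are at least $n-3$ such angles. Equality holds exactly when $|\Theta(P)|=n-2$ and $0\in\Theta(P)$, that is, when $n$ is odd and $P$ is similar to $W_n$ or $F_n$. For even $n$, the set $R_n$ attains $n-2$.
\end{proof}

\section{Repeated angles in general position}\label{sec:repeated}

Let $E(P)$ be the number of pairs of ordered triples $(z,a,w)$ and $(z',a',w')$, each consisting of distinct points of $P$, such that $\angle zaw=\angle z'a'w'$. In general position $E(P)=O(n^5)$, because the first five points confine $w'$ to two lines. We improve this bound by a power of $n$.

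We use the Balog--Szemer\'edi--Gowers theorem \cite[Section~2.5]{taovu} in the following form. Let $K\ge2$, and let $D\subset\CC^*$ be a finite non-empty set in which $x/y=x'/y'$ has at least $|D|^3/K$ solutions. Then some $D'\subseteq D$ satisfies $|D'|\ge K^{-C_4}|D|$ and $|D'/D'|\le K^{C_4}|D|$.

\begin{theorem}\label{thm:energy}
There is an absolute constant $\eta\in(0,1/4]$ such that $E(P)=O(n^{5-\eta})$ for every set $P$ of $n$ points in general position.
\end{theorem}

\begin{proof}
Put $L=2n^{C_4\eta}$. We choose $\eta$ so small that, for large $n$,
\begin{equation}\label{eq:eta}
4L\le n^{1-\eta}\qquad\text{and}\qquad 24+(8L^4)^C<\frac{n}{8L^3}.
\end{equation}
For $a\in P$ and $\xi\in\CC^*$, let $r_a(\xi)$ be the number of ordered pairs $z,w\in P\setminus\{a\}$ with $m_a(z)/m_a(w)=\xi$. Put $E_a=\sum_\xi r_a(\xi)^2$. The map $m_a$ is injective on $P\setminus\{a\}$, so $E_a\le n^3$.

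Call $a$ \emph{heavy} if $E_a\ge n^{3-\eta}$. For each heavy point $a$, the Balog--Szemer\'edi--Gowers theorem gives a set $Q_a\subseteq P\setminus\{a\}$ with $|Q_a|\ge n/L$ and $|m_a(Q_a)/m_a(Q_a)|\le Ln$.

Suppose that there are $h\ge4L$ heavy points, and let $d(z)$ be the number of sets $Q_a$ containing $z$. The average of $d(z)$ over $P$ is at least $h/L\ge4$. By convexity,
\[
\sum_{z\in P}d(z)(d(z)-1)(d(z)-2)\ge\sum_{z\in P}\max\{d(z)-2,0\}^3\ge n\Big(\frac{h}{2L}\Big)^3.
\]
So there are distinct heavy points $a_1,a_2,a_3$ for which $Q=Q_{a_1}\cap Q_{a_2}\cap Q_{a_3}$ has at least $n/(8L^3)$ elements. Theorem~\ref{thm:three} applies to $Q$ with $K=8L^4$. The special curves contain at most $24$ points of $P$, so $|Q|\le24+(8L^4)^C$. This contradicts \eqref{eq:eta}.

There are therefore fewer than $4L$ heavy points, and $\sum_aE_a\le2n^{4-\eta}$. By \eqref{eq:ratio}, equal angles give equal or reciprocal slope ratios. The Cauchy--Schwarz inequality now yields
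\[
E(P)\le2\sum_\xi\Big(\sum_{a\in P}r_a(\xi)\Big)^2\le2n\sum_{a\in P}E_a\le4n^{5-\eta}.\qedhere
\]
\end{proof}

It is shown in \cite{variants}, by random sampling, that $n$ points in general position contain $\Omega(n^{1/5})$ points whose angles are all different. The same argument, combined with Theorem~\ref{thm:energy}, gives a larger exponent.

\begin{corollary}
Every set $P$ of $n$ points in general position has a subset of size $\Omega(n^{(1+\eta)/5})$ in which no two angles are equal, apart from the identities $\angle zaw=\angle waz$.
\end{corollary}

\begin{proof}
A non-trivial equality between two angles involves $v$ points, where $3\le v\le6$. For $v=3$ it comes from an isosceles triangle. There are $O(n^2)$ of these, since each perpendicular bisector contains at most two points of $P$. For $v\in\{4,5\}$, some point occurs in only one of the two triples. Once the other points are fixed, it is confined to two lines or two circles, so there are $O(n^{v-1})$ such equalities. For $v=6$ there are $O(n^{5-\eta})$, by Theorem~\ref{thm:energy}.

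Let $s=\varepsilon n^{(1+\eta)/5}$ for a small constant $\varepsilon>0$, and keep each point independently with probability $s/n$. For large $n$, the expected number of surviving equalities is $O(s^5/n+s^6/n^{1+\eta})$. Since $\eta\le1/4$, this is $O(\varepsilon^4s)$, which is at most $s/2$ when $\varepsilon$ is small. Deleting one point from each surviving equality leaves at least $s/2$ points in expectation.
\end{proof}

\begin{thebibliography}{GGMT25}

\bibitem[Bec83]{beck}
J.~Beck.
\newblock On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry.
\newblock {\em Combinatorica}, 3:281--297, 1983.

\bibitem[BMP05]{bmp}
P.~Brass, W.~Moser, and J.~Pach.
\newblock {\em Research Problems in Discrete Geometry}.
\newblock Springer, 2005.

\bibitem[Cha09]{chang}
M.-C. Chang.
\newblock Some consequences of the polynomial Freiman--Ruzsa conjecture.
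\newblock {\em Comptes Rendus Math\'ematique}, 347:583--588, 2009.

\bibitem[DGN$^+$24]{dewar}
S.~Dewar, G.~Grasegger, A.~Nixon, Z.~Rosen, W.~Sims, M.~Sitharam, and D.~Urizar.
\newblock Angular constraints on planar frameworks.
\newblock arXiv preprint, March 2024.

\bibitem[EP95]{erdospurdy}
P.~Erd\H{o}s and G.~Purdy.
\newblock Extremal problems in combinatorial geometry.
\newblock In {\em Handbook of Combinatorics}, volume~1, pages 809--874. Elsevier, 1995.

\bibitem[ESS02]{ess}
J.-H. Evertse, H.~P. Schlickewei, and W.~M. Schmidt.
\newblock Linear equations in variables which lie in a multiplicative group.
\newblock {\em Annals of Mathematics}, 155:807--836, 2002.

\bibitem[FHJ$^+$23]{variants}
H.~L. Fleischmann, H.~B. Hu, F.~Jackson, S.~J. Miller, E.~A. Palsson, E.~Pesikoff, and C.~Wolf.
\newblock Distinct angle problems and variants.
\newblock {\em Discrete \& Computational Geometry}, 70, 2023.

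\bibitem[FKM$^+$23]{genpos}
H.~L. Fleischmann, S.~V. Konyagin, S.~J. Miller, E.~A. Palsson, E.~Pesikoff, and C.~Wolf.
\newblock Distinct angles in general position.
\newblock {\em Discrete Mathematics}, 346, 2023.

\bibitem[GGMT25]{ggmt}
W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao.
\newblock On a conjecture of Marton.
\newblock {\em Annals of Mathematics}, 201:515--549, 2025.

\bibitem[GMT25]{gmt}
B.~Green, F.~Manners, and T.~Tao.
\newblock Sumsets and entropy revisited.
\newblock {\em Random Structures \& Algorithms}, 66, 2025.

\bibitem[GT13]{gt}
B.~Green and T.~Tao.
\newblock On sets defining few ordinary lines.
\newblock {\em Discrete \& Computational Geometry}, 50:409--468, 2013.

\bibitem[KPR24]{kpr}
S.~V. Konyagin, J.~Passant, and M.~Rudnev.
\newblock On distinct angles in the plane.
\newblock arXiv preprint, 2024.

\bibitem[Mar03]{martin}
J.~Martin.
\newblock Geometry of graph varieties.
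\newblock {\em Transactions of the American Mathematical Society}, 355:4151--4169, 2003.

\bibitem[Mud24]{mudgal}
A.~Mudgal.
\newblock An Elekes--R\'onyai theorem for sets with few products.
\newblock {\em International Mathematics Research Notices}, 2024.

\bibitem[PR98]{pr}
B.~Poonen and M.~Rubinstein.
\newblock The number of intersection points made by the diagonals of a regular polygon.
\newblock {\em SIAM Journal on Discrete Mathematics}, 11:135--156, 1998.

\bibitem[Sch13]{schwartz}
R.~Schwartz.
\newblock Using the subspace theorem to bound unit distances.
\newblock {\em Moscow Journal of Combinatorics and Number Theory}, 3, 2013.

\bibitem[ST83]{st}
E.~Szemer\'edi and W.~T. Trotter.
\newblock Extremal problems in discrete geometry.
\newblock {\em Combinatorica}, 3:381--392, 1983.

\bibitem[TV06]{taovu}
T.~Tao and V.~Vu.
\newblock {\em Additive Combinatorics}.
\newblock Cambridge University Press, 2006.

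\bibitem[Ung82]{ungar}
P.~Ungar.
\newblock $2N$ noncollinear points determine at least $2N$ directions.
\newblock {\em Journal of Combinatorial Theory, Series A}, 33:343--347, 1982.

\end{thebibliography}

\end{document}
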